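\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title{Self-dual Einstein orbifolds with edge singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Compact self-dual Einstein 4--manifolds of positive scalar curvature were
classified in \cite{hit81, fr-ku}. The only ones are the round sphere and
$\CC\PP^2$. Orbifolds are much more plentiful. Infinite families were found in
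\cite{ga-la, hit96}, and every compact 3--Sasakian 7--manifold fibers over
such an orbifold. Their classification is open; the 3--Sasakian version is
\cite[Problem 8.2]{bg99}. This paper deals with the orbifolds whose
singular set is a smooth surface.

\begin{defn}\label{main.defn}
A {\it positive self-dual Einstein orbifold} is a compact, connected, oriented
Riemannian 4--orbifold $X$ with $\ric=3g$ and $W^+=0$. (Thus $\CC\PP^2$ gets the
opposite of its usual orientation.)

We say that $X$ has {\it edge singularities} if its singular set $\Sigma$ is a
nonempty disjoint union of closed connected surfaces $\Sigma_i$, and along $\Sigma_i$ the
local model is $\RR^2\times(\RR^2/\mu_{k_i})$, where $k_i\geq 2$ and $\mu_{k_i}$
acts by rotations. The underlying space of $X$ is then a manifold $M$, and the
metric has {\it cone angle} $2\pi/k_i$ along $\Sigma_i$.
\end{defn}

\begin{exmp}\label{four.exmp}
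For every $k\geq 2$ there are four known examples with cone angle $2\pi/k$.
The group $SU(2)$ acts nontrivially on each of them.
\begin{enumerate}
\item $(M,\Sigma)=(S^4,S^2)$, the quotient of the round sphere by $\mu_k$.
\item $(M,\Sigma)=(\CC\PP^2,\CC\PP^1)$, with the $U(2)$-invariant metric of
\cite{ped, ga-la, abreu}.
\item $(M,\Sigma)=(S^4,\RR\PP^2)$, with Hitchin's metric \cite{hit96}.
\item $(M,\Sigma)=(\CC\PP^2,\RR\PP^2)$, the branched double cover of Hitchin's
example with cone angle $\pi/k$.
\end{enumerate}
\end{exmp}

The classification results in the literature start from a group of symmetries.
Orbifolds with a 2--torus action are classified in \cite{ca-si}, and the
$SU(2)$-invariant metrics are described locally in \cite{tod, hit95}. Without
symmetry, the characteristic numbers of edge-cone metrics are computed in
\cite{at-le} and their deformations are studied in \cite{lo-vi}. Our main result
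assumes nothing about the symmetries of $X$ or the topology of $M$ and $\Sigma$.

\begin{thm}\label{main.thm}
Let $X$ be a positive self-dual Einstein orbifold with edge singularities. Assume
that the cone angles are all equal, or that they are all less than $\pi$. Then
$\Sigma$ is connected and $X$ is isometric to one of the orbifolds in
(\ref{four.exmp}).
\end{thm}

Boyer and Galicki also ask whether $S^7$ has a nonstandard 3--Sasakian structure,
and whether an exotic 7--sphere can be 3--Sasakian \cite[Sec.8]{bg99}. The three
Reeb fields of a 3--Sasakian manifold generate either $Sp(1)$, as on the round
sphere, or $SO(3)$. In the first case the answer to both questions is no.

\begin{thm}\label{sphere.thm}
Let $Y$ be a compact 3--Sasakian manifold with the integral homology of $S^7$.
If $Sp(1)$ acts effectively on $Y$ then $Y$ is the round sphere.
\end{thm}

Two cases are not settled here: edge singularities where the angle $\pi$ occurs
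together with smaller angles, and 3--Sasakian homology spheres with group $SO(3)$.

As in Hitchin's proof for manifolds \cite[13.30]{besse}, the plan is to get Killing
fields from an index theorem. The formulas are derived in Section 1. They contain
the Euler characteristic of $\Sigma$ and by themselves they give no Killing
field. The key step, in Section 2, is to use the twistor lines that are invariant
under the local group of an edge. The angle $\pi$ needs in addition Mori theory,
which was applied to smooth twistor spaces in \cite{le-sa}. Section 3 classifies the
$SU(2)$-invariant metrics and completes the proof of (\ref{main.thm}). Homology
spheres are treated in Section 4.

\section{Riemann--Roch on the twistor space}

\begin{say}[The twistor space]\label{twistor.say}
Let $X$ be a positive self-dual Einstein orbifold. We use the following facts; see
\cite{hit81, sal} and, for orbifolds, \cite[Chaps.12--13]{bg08}.

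The unit sphere bundle $Z$ of $\Lambda^+$ is a projective 3--dimensional orbifold.
The horizontal distribution $D$ is the kernel of a holomorphic contact form
$\theta:T_Z\to L$. The orbifold line bundle $L\cong\det D$ is ample and
$K_Z\cong L^{-2}$. Over an orbifold chart the fibers, called {\it twistor lines},
are rational curves with normal bundle $\OO(1)^2$, and $\theta$ identifies their
tangent bundle with $L$. The antipodal map is a real structure on $Z$. Finally,
$H^0(Z,L)$ is the complexification of the space of Killing fields of $X$.

Set
$$
v:=(L^3),\qquad d:=h^0(Z,L)\qtq{and} d_2:=h^0(Z,L^2).
$$
The section ring of $L$ is a domain, hence
$$
d_2\geq 2d-1.\eqno{(\ref{twistor.say}.1)}
$$
Bochner's argument gives $b_1(X)=b^+(X)=0$, so the intersection form is negative
definite. We write $b:=b_2(X)$.
\end{say}

\begin{say}[Second differences]\label{RR.say}
Set
$$
\phi(J):=\chi(Z,L^J)-2\chi(Z,L^{J-1})+\chi(Z,L^{J-2}).
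$$
If $L$ has a square root, we also allow $J\in\frac12\ZZ$. By Kodaira vanishing,
$$
\phi(1)=d-2\qtq{and}\phi(2)=d_2-2d+1.\eqno{(\ref{RR.say}.1)}
$$

Put $c(\zeta):=(1-\zeta^{-1})^{-1}-\frac12$. If $x_1,x_2$ are the Chern roots of $D$
then $\ell=x_1+x_2$ is the Chern class of $L$, and
$$
\frac{(1-e^{-\ell})^2}{(1-e^{-\ell})(1-e^{-x_1})(1-e^{-x_2})}=c(e^{x_1})+c(e^{x_2}).
$$
In all our cases the local groups of $Z$ are cyclic. Kawasaki's Riemann--Roch theorem
\cite{kaw} writes $\phi(J)$ as a sum over the fixed loci of their elements $g$. Using
the above identity and $x\,c(e^x)=1+O(x^2)$, we find the following terms. All integrals
are orbifold integrals.
\begin{enumerate}
\item[(i)] The identity contributes $Jv$.
\item[(ii)] If $g$ fixes a curve $C$ tangent to $D$ and acts on $L$ by $\zeta\neq1$,
it contributes
$$
\zeta^J\Bigl(J\int_Cc_1(L)+c(\zeta)\int_Cc_1(T_C)\Bigr).
$$
\item[(iii)] If $g$ has an isolated fixed point whose local group has order $n$, and
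$g$ has eigenvalues $\zeta_1,\zeta_2$ on $D$, it contributes
$\frac1n(\zeta_1\zeta_2)^J\bigl(c(\zeta_1)+c(\zeta_2)\bigr)$.
\item[(iv)] If $g$ fixes a curve and acts trivially on $L$, it contributes $0$.
\end{enumerate}
For half integral $J$, the $J$th powers denote the eigenvalue of $g$ on $L^J$.

We also need the sums
$$
S_n(m):=\sum_{\zeta^n=1,\ \zeta\neq1}\zeta^mc(\zeta)=
\begin{cases}\frac n2-m&\mbox{if $0<m<n$,}\\ 0&\mbox{if $m=n$.}\end{cases}
\eqno{(\ref{RR.say}.2)}
$$
These follow from $c(\zeta^{-1})=-c(\zeta)$ by induction on $m$.
\end{say}

\begin{notation}\label{edge.not}
From now until the end of Section 3, $X$ has edge singularities. Let $\chi_i$ be the
Euler characteristic of $\Sigma_i$ and $e_i\in\ZZ$ its normal Euler number in $M$.
(This is defined even if $\Sigma_i$ is not orientable.) Set
$$
\chi:=\sum\chi_i,\qquad e:=\sum e_i\qtq{and} \nu:=2(4-b-2\chi-e).
$$

The group $\mu_{k_i}$ has two fixed points on each twistor line over $\Sigma_i$, namely
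the two complex structures that preserve $T\Sigma_i$. These points form a smooth curve
$C_i\subset Z$ tangent to $D$, whose underlying space is the orientation cover of
$\Sigma_i$. The group acts by one and the same faithful character on $L$ and on the
normal bundle $N$ of $C_i$. The $k_i$th power of $D/T_{C_i}$ is the pull back of the normal bundle of
$\Sigma_i\subset M$. Thus
$$
\int_{C_i}c_1(T_{C_i})=\frac{2\chi_i}{k_i}\qtq{and}
\delta_i:=\int_{C_i}c_1(L)=\frac{2\chi_i}{k_i}+\frac{2e_i}{k_i^2}>0.
\eqno{(\ref{edge.not}.1)}
$$
\end{notation}

\begin{prop}\label{RR.prop} The following hold.
\begin{enumerate}
\item $v=\nu+\sum(\delta_i+2\chi_i/k_i)$.
\item $d=2+\chi+\nu$. In particular, $d\equiv\chi\mod 2$.
\item If every $k_i\geq3$ then $d_2=4d-5-\chi$.
\item If every $k_i=2$ then $4v=3d+2+\chi-2b$.
\end{enumerate}
\end{prop}

Proof. Since $L$ is the vertical tangent bundle,
$v=2p_1(\Lambda^+)=2(2\chi_{orb}+3\tau_{orb})$. By \cite{at-le},
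$$
\chi_{orb}=2+b-\sum\bigl(1-k_i^{-1}\bigr)\chi_i\qtq{and}
3\tau_{orb}=-3b-\sum\bigl(1-k_i^{-2}\bigr)e_i.
$$
Together with (\ref{edge.not}.1) this gives (1). If $J$ is an integer and
$0<J<k_i$ for every $i$, then (\ref{RR.say}) gives
$$
\phi(J)=Jv+\sum\Bigl(-J\delta_i+\frac{2\chi_i}{k_i}\Bigl(\frac{k_i}2-J\Bigr)\Bigr)
=\chi+J\nu.
$$
Taking $J=1,2$ in (\ref{RR.say}.1) we get (2) and (3). If every $k_i=2$ then (1) reads
$4v=4\nu+8\chi+2e=3\nu+4\chi+8-2b$, and (4) follows from (2).\qed

\section{Existence of Killing fields}

\begin{say}[Invariant twistor lines]\label{lines.say}
Fix a point $x\in\Sigma_i$ and write $k=k_i$, $C=C_i$. Let $U$ be an orbifold chart at $x$
and $Z_U$ its twistor space. The fixed locus of $\mu_k$ on $Z_U$ consists of two curves
$C_0,C_\infty$. They are local pieces of $C$.

The small deformations of the twistor line over $x$ form a complex manifold with tangent
space $T_xU\otimes\CC$. The $\mu_k$-invariant ones form a smooth surface $B$ with tangent
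space $T_x\Sigma\otimes\CC$. Shrinking $B$, we can write this family as an equivariant map
$$
F:\PP^1\times B\to Z_U,
$$
where $\mu_k$ multiplies the coordinate $z$ on $\PP^1$ by roots of unity. The sections
$z=0,\infty$ map to $C_0,C_\infty$.

A vector in $T_xU\otimes\CC$ corresponds to the normal field whose value at a complex
structure $I$ is its $(1,0)$ part with respect to $I$. The plane $T_x\Sigma$ is a complex
line for the two opposite complex structures $z=0,\infty$, and it is totally real for
all the others. Therefore
\begin{enumerate}
\item the image of $F$ contains an open set, and
\item the map $B\to C_0\times C_\infty$ is a local isomorphism.
\end{enumerate}

Use $\theta$ to identify $F^*L$ with $T_{\PP^1}$. The only $\mu_k$-invariant sections of
$T_{\PP^1}$ are the multiples of $z\partial_z$. Thus
$$
F^*\theta=\Bigl(\frac{dz}z+\alpha\Bigr)\otimes z\partial_z
\eqno{(\ref{lines.say}.3)}
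$$
for some holomorphic 1--form $\alpha$ on $B$. Similarly, if $0<j<k$ and
$f\in H^0(Z,L^j)$, then
$$
F^*f=h\cdot(z\partial_z)^j\eqno{(\ref{lines.say}.4)}
$$
for some function $h$ on $B$, and $h\not\equiv0$ if $f\neq0$. The group $\mu_k$ acts
nontrivially on $\sym^aN^*\otimes L^j$ for $0\leq a<j$, so $f$ vanishes to order at least
$j$ along $C$. By (\ref{lines.say}.4), the order is exactly $j$ if $f\neq0$.
\end{say}

\begin{lem}\label{negative.lem}
If $k_i\geq3$ and $\chi_i<0$ for some $i$, then $d=d_2=0$.
\end{lem}

Proof. It is enough to show that $d_2=0$. Assume that $0\neq f\in H^0(Z,L^2)$ and keep the
notation of (\ref{lines.say}). The contact form gives a surjection $N\to L$ with kernel
$D/T_C\cong L\otimes T_C^{-1}$. Hence, on the curve underlying $C$, there is an exact
sequence
$$
0\to\OO_C\stackrel{\theta}{\to}N^*\otimes L\to T_C\to0.
$$
Every component of $C$ has genus at least 2, so the positive powers of $T_C$ have no
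sections. Thus the quadratic term of $f$, which is a section of $\sym^2(N^*\otimes L)$, is
a constant multiple of $\theta^2$ on each component of $C$. Letting $z\to0$ in
(\ref{lines.say}.4) we see that $h$ equals this constant. We may assume that $h=1$.

On $Z\setminus(f=0)$ the form $\theta/\sqrt f$ is a contact form, defined up to sign. The
kernel of its differential is an algebraic foliation of rank 1. By (\ref{lines.say}.3--4),
$$
F^*d\bigl(\theta/\sqrt f\bigr)=\pm d\alpha,
$$
so the invariant twistor lines are tangent to this foliation. By (\ref{lines.say}.1) they
cover an open set, hence the general leaf is algebraic. The images in $Z$ of the invariant
lines meet $C$ in exactly two points, so the same holds for the closure of a general leaf.
Sending a general point of $Z$ to these two points defines a rational map
$$
Z\dashrightarrow\sym^2C.
$$
By (\ref{lines.say}.2) it dominates an irreducible component of $\sym^2C$. This component
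carries a nonzero holomorphic 1--form, hence so does a resolution of $Z$. That is
impossible since $Z$ has rational singularities and $H^1(Z,\OO_Z)=0$.\qed

\begin{lem}\label{torus.lem}
If $d=2$ then $\chi\geq2$. If $d\geq3$ then $SU(2)$ acts nontrivially on $X$ by isometries.
\end{lem}

Proof. If $d=2$ then a 2--torus acts on $X$. On each $\Sigma_i$ either it has an open orbit,
and then $\Sigma_i$ is a torus, or some circle acts trivially. Such a circle rotates the
normal planes and so orients them. In both cases $\Sigma_i$ is orientable, hence
$e_i\leq0$. Now (\ref{edge.not}.1) shows that $\Sigma_i$ is a sphere.

Since $M$ has nonzero Euler characteristic, a torus acting effectively on $X$ has a fixed
point, so its dimension is at most 2. Thus the identity component of the isometry group is
not abelian if $d\geq3$.\qed

\begin{prop}\label{small.angle.prop}
If every $k_i\geq3$ then $d\geq3$.
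\end{prop}

Proof. If some $\chi_i<0$ then (\ref{negative.lem}) and (\ref{RR.prop}.3) give $d=0$ and
$\chi=-5$. This contradicts the congruence in (\ref{RR.prop}.2). Hence $\chi\geq0$.

Combining (\ref{RR.prop}.3) with (\ref{twistor.say}.1) gives $2d\geq4+\chi$. So $d\geq2$,
and $d=2$ is excluded by (\ref{torus.lem}).\qed

\begin{say}[Cone angle $\pi$]\label{pi.say}
Assume that every $k_i=2$ and $\pi_1^{orb}(X)=1$. Then $M$ is simply connected. If a
nonempty union of the $\Sigma_i$ were zero in $H_2(M,\ZZ/2)$, the double cover of $M$
branched along it would be an orbifold cover of $X$. Thus
\begin{enumerate}
\item the classes $[\Sigma_i]\in H_2(M,\ZZ/2)$ are linearly independent. In particular,
$b\geq1$.
\end{enumerate}

The variety underlying $Z$ has transversal $A_1$ singularities along $\bigcup C_i$. Blowing
up this curve gives a smooth projective 3--fold $\tilde Z$ with exceptional divisor
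$E=\PP(N)$. We denote the pull back of $L$ again by $L$; it is a nef and big
${\mathbb Q}$-divisor. Local sections of $L$ are odd functions on the charts, hence
$$
A:=L-\tfrac12E
$$
is the class of a line bundle with $H^0(\tilde Z,A)=H^0(Z,L)$. The blow up is crepant, so
$K_{\tilde Z}=-2L=-2A-E$. With $\delta:=\sum\delta_i=\chi+e/2$ we have
$$
(L^2\cdot E)=0,\qquad (L\cdot E^2)=-4\delta\qtq{and}(E^3)=8\chi-16\delta.
$$
(Here $E|_E=\OO_{\PP(N)}(-2)$, and $L$ and $N$ have degree $2\delta$ and $4\delta-2\chi$ on
the underlying curve.) Using (\ref{RR.prop}.1) we obtain
$$
(A^3)=\nu,\qquad (A^2\cdot E)=2\chi\qtq{and}
\bigl((K_{\tilde Z}+A)^2\cdot A\bigr)=\nu+4\delta=8-2b.
\eqno{(\ref{pi.say}.2)}
$$
\end{say}

\begin{prop}\label{pi.prop}
If every $k_i=2$ and $\pi_1^{orb}(X)=1$ then $d\geq3$.
\end{prop}

Proof. Assume first that $d=0$. Then $\chi$ is even and $\chi>2b-2$ by (\ref{RR.prop}.2) and
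(\ref{RR.prop}.4). By (\ref{pi.say}.1), $\Sigma$ has at most $b$ components. So it consists
of exactly $b$ spheres. Their classes are orthogonal and span a sublattice of odd index in
the unimodular lattice $H_2(M,\ZZ)$, hence $\prod|e_i|$ is an odd square. We have $e_i>-4$
by (\ref{edge.not}.1). Thus every $e_i$ is $-1$ or $-3$, and the number $n$ of
$(-3)$-spheres is even.

The equation $d=0$ says that $e=5-4b$, that is, $2n=3b-5$. Since $0\leq n\leq b$, this
forces $b=3$ and $n=2$. The orthogonal complement of the $(-1)$-sphere is a negative definite
unimodular lattice of rank 2, so its form is $-x^2-y^2$. This form does not represent $-3$,
a contradiction.

Assume next that $d\in\{1,2\}$. We claim that $|L|$ has an irreducible and reduced member $S$.
Twistor lines can be deformed in all directions with one point kept fixed, so every
prime divisor on $Z$ has positive degree on a general twistor line. A real divisor has even
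degree, and $L$ has degree 2.

If $d=2$, the fixed part of $|L|$ is real, hence zero. If the general member were reducible
then, by Bertini's theorem and $H^1(Z,\OO_Z)=0$, it would be the sum of two members of a
linear pencil. This would give $d\geq3$.

If $d=1$ then $\chi$ is odd, so some $\Sigma_i$ is not orientable and $C_i$ is irreducible
and real. The unique member $S$ of $|L|$ is real. If it is not a prime divisor, it is the sum
of two conjugate divisors of degree 1, and both contain $C_i$. This is impossible since $S$
has multiplicity 1 along $C_i$ by (\ref{lines.say}). The claim is proved.

Again by (\ref{lines.say}), the birational transform $W\subset\tilde Z$ of $S$ is a member of
$|A|$. Since $-A\equiv K_{\tilde Z}+\frac12E+L$, Kawamata--Viehweg vanishing gives
$\chi(\tilde Z,-A)=0$, hence $\chi(W,\OO_W)=1$.

We show that $A$ is nef. The cone of curves of $\tilde Z$ is spanned by finitely many curves
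since $-K_{\tilde Z}$ is nef and big. Assume that $A$ is negative on an extremal ray $R$.
The $K_{\tilde Z}$-trivial curves are the fibers of $E$, and $A$ has degree 1 on them. So $R$ is
$K_{\tilde Z}$-negative, and all its curves lie in $W$. By the classification of extremal
contractions of smooth 3--folds \cite[3.3]{mori}, they cover $W$, and $W$ is a plane, a
quadric or a $\PP^1$-bundle over a smooth curve. As $\chi(W,\OO_W)=1$, we get $(K_W^2)\geq8$.
But $(K_W^2)=8-2b\leq6$ by (\ref{pi.say}.1--2), a contradiction.

Thus $A$ is nef, and (\ref{pi.say}.2) gives $\nu\geq0$ and $\chi\geq0$. Now
$d=2+\chi+\nu$ forces $d=2$ and $\chi=0$, contrary to (\ref{torus.lem}).\qed

\section{Orbifolds with $SU(2)$-symmetry}

\begin{prop}\label{su2.prop}
Let $X$ be a positive self-dual Einstein orbifold with edge singularities on which $SU(2)$
acts nontrivially by isometries. Then $X$ is one of the orbifolds in (\ref{four.exmp}).
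\end{prop}

The four examples are pairwise different. Thus it is enough to show that $\Sigma$ is connected
and that there are at most four such orbifolds with a given cone angle $2\pi/k$. We find at
most one in (\ref{dim2.say}), one in (\ref{biaxial.say}) and two in (\ref{triaxial.say}).
The explicit solutions of \cite{tod, hit95} are not needed for this.

\begin{say}[Orbits of dimension 2]\label{dim2.say}
If the principal orbits are surfaces, the metric is locally a warped product with fiber $S^2$.
It has orientation reversing local isometries, so $W^-=0$ as well. Hence $X=S^4/\Gamma$, where
$\Gamma$ centralizes the standard $SO(3)\subset SO(5)$. This centralizer is $O(2)$, and the
elements of $O(2)\setminus SO(2)$ have isolated fixed points on $S^4$. Thus
$\Gamma\subset SO(2)$ and $X$ is (\ref{four.exmp}.1).
\end{say}

\begin{say}[The differential equations]\label{ode.say}
Assume from now on that the principal orbits have dimension 3. Their union is
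$I\times SU(2)/K$, where $I$ is an open interval and $K$ is finite. Since $M$ is oriented,
the orbit at each end of $I$ is a point or a surface. Every $\Sigma_i$ is one of these two
orbits. If one of them is a point then $K$ is trivial.

Write the metric as $dt^2+g_t$, and let $P_t$ be the matrix of $g_t$ with respect to a
biinvariant metric. The vanishing of the mixed components of the Ricci tensor says that
$P_t^{-1}P_t'$ is symmetric. So $P_t$ and $P_t'$ can be diagonalized simultaneously for one
value of $t$. By uniqueness for the Einstein equation in $t$, the metric stays diagonal:
$$
g=dt^2+\sum f_i(t)^2\sigma_i^2,\qquad d\sigma_i=\sigma_j\wedge\sigma_l.
$$
Here the $\sigma_i$ are left invariant and $(i,j,l)$ is a cyclic permutation of $(1,2,3)$.
We choose the signs of the $f_i$ such that the forms
$\omega_i=f_i\,dt\wedge\sigma_i+f_jf_l\,\sigma_j\wedge\sigma_l$ span $\Lambda^+$.

In this frame the Levi-Civita connection of $\Lambda^+$ has components $a_i(t)\sigma_i$, and
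its curvature has components $a_i'\,dt\wedge\sigma_i+(a_i+a_ja_l)\,\sigma_j\wedge\sigma_l$
(cf.\ \cite{tod, fi-pa}). The conditions $\ric=3g$ and $W^+=0$ say that these are equal to
$-\omega_i$. That is,
$$
a_i'=-f_i\qtq{and}a_i+a_ja_l=-f_jf_l.\eqno{(\ref{ode.say}.1)}
$$
In particular, each $a_i$ is strictly monotone on $I$. We note two consequences:
$$
(f_jf_l)'=f_i+a_jf_l+a_lf_j\qtq{and}(1-a_i^2)(a_j^2-a_l^2)=f_i^2(f_l^2-f_j^2).
\eqno{(\ref{ode.say}.2)}
$$

We are free to change the signs of two of the triples $(\sigma_i,f_i,a_i)$. If $a_j=a_l$ at
some point of $I$ then $f_j=f_l$ there, and by uniqueness both equalities hold on all of $I$.
So there are two cases. In the {\it biaxial} case we may assume that $a_2=a_3$ and $f_2=f_3$.
In the {\it triaxial} case the $|a_i|$ are pairwise distinct at every point of $I$.
\end{say}

\begin{say}[Boundary conditions]\label{boundary.say}
At a 2--dimensional orbit exactly one $f_i$ vanishes, and $f_i'\neq0$ there. The circle in
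$SU(2)$ dual to $\sigma_i$ has length $4\pi$. If it contains $n_i$ elements of $K$, the cone
angle along the orbit is $4\pi|f_i'|/n_i$.

At this end (\ref{ode.say}.2) gives $(f_i'-a_i)f_j=f_l$ and $(f_i'-a_i)f_l=f_j$. Hence
$f_l=\epsilon f_j$ and $f_i'=a_i+\epsilon$ for some $\epsilon=\pm1$. From (\ref{ode.say}.1) we get
$a_j=-a_ia_l$, $a_l=-a_ia_j$ and $a_i+a_ja_l=-\epsilon f_j^2$. There are two possibilities.
\begin{enumerate}
\item[(I)] $a_j=a_l=0$, $a_i\neq0$ and $|f_i'|=\bigl||a_i|-1\bigr|$.
\item[(II)] $a_i=\epsilon$, $a_l=-\epsilon a_j$, $|a_j|>1$ and $|f_i'|=2$. In this case
$(a_j^2-a_l^2)'=-4a_jf_j\neq0$, so the metric is triaxial.
\end{enumerate}
The two ends are not both of type I, since otherwise one of the monotone functions $a_j$ would
vanish at both.
\end{say}

\begin{say}[The biaxial case]\label{biaxial.say}
By (\ref{boundary.say}), one end is $\Sigma$, which is of type I with $i=1$, and the other end is
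a point. Thus $K$ is trivial. Set $u:=1+a_1$ and $y:=a_2^2$. Then
$$
f_2^2=1-u-y,\qquad f_1f_2=-a_2u\qtq{and}\frac{dy}{du}=\frac{2(u+y-1)}u.
$$
So $u\neq0$ on $I$ and, for some constant $\lambda$,
$$
y=1-2u+\lambda u^2\qtq{and}f_2^2=u(1-\lambda u).
$$
Along $\Sigma$ we have $y=0$ and $|u|=|f_1'|=1/(2k)$, hence $\lambda<0$.

At the other end $f_2=0$ and $yu=0$. If $u\neq0$ there, then $u=1/\lambda<0$ and $y=1-u>0$,
which is impossible. So $u$ tends to $0$, and $f_2^2>0$ shows that $u>0$ on $I$. Therefore $u$
runs from $0$ to $1/(2k)$ and $\lambda=-4k(k-1)$. This determines $f_1^2$, $f_2^2$ and
$dt^2=du^2/f_1^2$, and so it determines $X$.
\end{say}

\begin{say}[The triaxial case]\label{triaxial.say}
By (\ref{ode.say}.2) the $f_i^2$ are pairwise distinct for general $t$, so $K$ is contained in
the quaternion group $Q_8$. An end of type II has cone angle $8\pi/n_i\geq2\pi$. Thus it is not
part of $\Sigma$, and it has $n_i=4$. It follows that $\Sigma$ is a single orbit, of type I.

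Assume that the other end is a point. Then $K$ is trivial and $\Sigma=S^2$, so $d$ is even by
(\ref{RR.prop}.2) and $d\geq4$. Hence a circle of isometries fixes $\Sigma$ pointwise. It
commutes with $SU(2)$ and preserves the principal orbits, so it acts on them by right
translations. This is impossible since the $f_i^2$ are distinct.

Thus the other end is of type II. Let it be the initial point of $I$. Comparing the boundary
values, we can number the $a_i$ and choose signs such that
$$
p:=-a_1,\quad q:=a_2,\quad x:=a_3\qtq{satisfy}p>q>x>0.
$$
At the initial point $x=1$ and $p=q=\lambda$ for some $\lambda>1$. Along $\Sigma$ we have
$x=q=0$. So $f_2,f_3>0$, and (\ref{ode.say}.1) becomes
$$
f_2f_3=p-qx,\qquad f_1f_3=px-q,\qquad f_1f_2=pq-x.
$$
The last expression is positive at the initial point, hence $f_1>0$, $px>q$ and $p$ is
increasing. The cone angle along $\Sigma$ is $2\pi/k$, so the final value of $p$ is
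$1+n_1/(2k)$. Since $n_3=4$, either $K=Q_8$ and $n_1=4$, or $K$ is cyclic of order 4 and $n_1=2$.

It remains to show that the final value of $p$ determines the solution. With $\tau:=1-x$ as the
variable,
$$
\frac{dp}{d\tau}=\frac{pq-x}{p-qx}\qtq{and}\frac{dq}{d\tau}=-\frac{pq-x}{px-q}.
\eqno{(\ref{triaxial.say}.1)}
$$
For fixed $x$ the region $px>q>x$ is convex. On it the off diagonal entries of the Jacobian of
the right hand sides are
$$
\frac{p^2-x^2}{(p-qx)^2}>0\qtq{and}\frac{q^2-x^2}{(px-q)^2}>0.
$$
Take two solutions with initial values $\lambda>\tilde\lambda$. Their difference
$(\Delta p,\Delta q)$ satisfies a linear system with positive off diagonal entries. Both
components are positive for small $\tau$, hence for all $\tau<1$. The first diagonal entry is an
average of $x(1-q^2)/(p-qx)^2$, which is bounded near $\tau=1$. So $\Delta p$ is still positive
at $\tau=1$. Thus the final value of $p$ determines $\lambda$.

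The system (\ref{triaxial.say}.1) is singular at $\tau=0$, so we must also check that $\lambda$
determines the solution. Set $s:=p+q$ and use the increasing function $y:=(p-q)^2$ as the
variable. Then
$$
\frac{d\tau}{dy}=\frac{(2-\tau)^2-\tau^2s^2/y}{8(2-\tau)G}\qtq{and}
\frac{ds}{dy}=-\frac{\tau s}{2(2-\tau)y},
$$
where $G:=pq-x=\frac14(s^2-y)-1+\tau$ tends to $\lambda^2-1>0$ as $y\to0$. The first equation
shows that $\tau=O(y)$. For two solutions with the same $\lambda$, let $m(y)$ be the maximum of
$|\Delta\tau|+|\Delta s|$ on $[0,y]$. Then
$$
|\Delta\tau'|=O(m)\qtq{and}|\Delta s'|=O\bigl(m+|\Delta\tau|/y\bigr).
$$
Integrating the first estimate and then the second gives $m(y)=O\bigl(y\,m(y)\bigr)$. So the two
solutions agree for small $y$, hence everywhere.

Thus there is at most one metric for each of the two groups $K$. This completes the proof of
(\ref{su2.prop}).\qed
\end{say}

\begin{say}[Proof of (\ref{main.thm})]
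If every $k_i\geq3$, apply (\ref{small.angle.prop}), (\ref{torus.lem}) and (\ref{su2.prop}).
If every $k_i=2$ and $\pi_1^{orb}(X)=1$, use (\ref{pi.prop}) in place of
(\ref{small.angle.prop}).

Assume finally that every $k_i=2$ and $\Gamma:=\pi_1^{orb}(X)\neq1$. This group is finite by
Myers' theorem. Write $X=X'/\Gamma$ and let $\Sigma'$ be the singular set of $X'$. If $\Sigma'$ is
empty then $X'$ is $S^4$ or $\CC\PP^2$ with its standard metric \cite{hit81, fr-ku}. Otherwise
$X'$ is on our list. By (\ref{pi.say}.1) its underlying manifold is then $\CC\PP^2$, and $\Sigma'$
is nonzero in mod 2 homology.

Every $1\neq g\in\Gamma$ has positive Lefschetz number, hence a fixed point. Since the nontrivial
local groups of $X$ are rotation groups of order 2, $g$ is an involution and its fixed set $F_g$
is a surface. Moreover the $F_g$ are disjoint from each other and from $\Sigma'$.

On $S^4$ the $F_g$ are great spheres, and any two of these meet. On $\CC\PP^2$ we use Arnold's
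congruence $[F_g]\cdot\xi\equiv\xi\cdot g_*\xi\mod2$ for $\xi\in H_2$ \cite{arnold}. It shows that
$F_g$ is nonzero in mod 2 homology, and any two such surfaces meet. In both cases $|\Gamma|=2$ and
$\Sigma'=\emptyset$. Thus $X$ is the quotient of $S^4$ by a rotation or of $\CC\PP^2$ by complex
conjugation. Both have an $SO(3)$-action, and (\ref{su2.prop}) applies.\qed
\end{say}

\section{3--Sasakian homology spheres}

In this section $Y$ is as in (\ref{sphere.thm}), and we assume that it is not the round sphere.

\begin{notation}\label{3S.not}
Let $T\subset Sp(1)$ be a circle, and let $j$ be an element of its normalizer outside $T$. The
stabilizers of $Sp(1)$ on $Y$ are finite. The quotient $X:=Y/Sp(1)$ is a positive self-dual
Einstein orbifold with $b=0$, and its twistor space is $Z=Y/T$ \cite[Chap.13]{bg08}. The real
structure is induced by $j$. The Seifert bundle $Y\to Z$ corresponds to an orbifold line bundle $H$
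with $H^2\cong L$. A stabilizer $\Gamma\subset Sp(1)$ acts on the tangent space ${\mathbb H}$ of $X$ by
$w\mapsto\gamma w\rho(\gamma)^{-1}$ for some homomorphism $\rho:\Gamma\to Sp(1)$.

A nonzero section of $H$ would give a holomorphic function of degree 1 on the metric cone over $Y$,
hence an eigenfunction on $Y$ with eigenvalue 7. By Obata's theorem \cite{obata} $Y$ would be round.
(This is the Lichnerowicz obstruction of \cite{gmsy}.) Thus, by Kodaira vanishing,
$$
\phi(\tfrac12)=h^0(Z,H)=0.\eqno{(\ref{3S.not}.1)}
$$
\end{notation}

\begin{say}[The singularities of $X$]\label{smith.say}
For a power $q>1$ of a prime $p$, let $Y_q$ be the fixed set of $\mu_q\subset T$. It has odd
dimension and it is invariant under $j$. By Smith theory \cite[Chap.III]{bredon} it is empty or a
mod $p$ homology sphere, so it is connected.

At a point of $Y_2$ the element $-1$ acts on ${\mathbb H}$ by $-1$, since the action on $Y$ is
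effective. So $Y_2$ is empty or a single orbit $Sp(1)/\Gamma_0$. In the latter case call its image
$x_0\in X$ the {\it special point}. The group $\Gamma_0$ contains $-1$ and its abelianization has
odd order, so it is binary tetrahedral or binary icosahedral. Since $\rho(-1)=1$, either $\rho$ is
trivial, or $\Gamma_0$ is binary tetrahedral and the image of $\rho$ has order 3.

At a point $y\notin Y_2$ the stabilizer $\Gamma$ is cyclic of odd order, and we may assume that
$\Gamma\subset T$. Let $q$ divide $|\Gamma|$. If $Y_q$ were a circle, it would be the orbit $Ty$.
Then $\Gamma$ would contain an element of $jT$, and these have order 4. So $Y_q$ has dimension 3,
which means that $\mu_q$ acts trivially on one of the two eigenlines of $\Gamma$ in $D$. Therefore
the local model of $X$ is $(\CC/\mu_m)\times(\CC/\mu_n)$ with $m,n$ odd and relatively prime.

Thus, away from $x_0$, the singular set of $X$ is a union of surfaces $\Sigma_i$ of odd orders
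$k_i\geq 3$ which may cross each other. Let $\Sigma_i^0$ be what remains of $\Sigma_i$ after removing the
crossing points and $x_0$. Its orientation cover is obtained by removing finitely many points from
the connected curve $C_i=Y_p/T$, where $p$ divides $k_i$. Hence $\Sigma_i^0$ is connected and
{\it not orientable}. Set $\chi^0:=\sum\chi(\Sigma_i^0)$.
\end{say}

\begin{lem}\label{3S.RR.lem}
We have $d-2=\chi^0+u_0$ and $d_2-2d+1=\chi^0+w_0$, where
$$
(u_0,w_0)=\begin{cases}
(0,0)&\mbox{if there is no special point,}\\
(-3,-8)&\mbox{if $\rho$ is trivial at $x_0$,}\\
(0,1)&\mbox{if $\rho$ is nontrivial at $x_0$.}
\end{cases}
$$
\end{lem}

Proof. By (\ref{RR.say}.1) and (\ref{3S.not}.1), the two left hand sides are equal to
$$
u:=\phi(1)-2\phi(\tfrac12)\qtq{and}w:=\phi(2)-4\phi(\tfrac12).
$$
We compute these by (\ref{RR.say}). All terms that are proportional to $J$ cancel.

On $\mu_k$ with $k$ odd we have $\zeta^{1/2}=\zeta^{(k+1)/2}$, and $S_k\bigl(\frac{k+1}2\bigr)=-\frac12$.
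Hence a curve $C_i$ contributes $\frac{k_i}2\int_{C_i}c_1(T_{C_i})$ to both $u$ and $w$. This is
$\chi(\Sigma_i^0)$, plus $\frac1{2r}$ for each point of $C_i$ whose local group has order $rk_i$ with
$r>1$. At a point of $Z$ where two curves of orders $m,n$ cross, the elements with an isolated fixed
point contribute $-\frac1{mn}\bigl(\frac m2+\frac n2\bigr)$ to both $u$ and $w$. This cancels the
terms $\frac1{2n}+\frac1{2m}$ that come from the two curves.

It remains to consider the twistor line over $x_0$. The element $-1$ contributes nothing by
(\ref{RR.say}.iv). There are three points with a larger local group $\mu_n$, where $n=4,6,6$ or
$n=4,6,10$. Let $\eta\in\mu_n$ act on $H$ by $\eta$.

If $\rho$ is trivial on $\mu_n$, both eigenvalues on $D$ are $\eta$ and the point contributes
$\frac2nS_n(2J)$ to $\phi(J)$. Its contribution to $(u,w)$ is $(-1,-2)$ for $n=4$ and $(-1,-3)$ for
$n>4$. If $\rho$ is trivial, the sum is $(-3,-8)$.

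If $\rho$ is nontrivial, it is still trivial on $\mu_4$. At each of the two points with $n=6$ the
eigenvalues on $D$ are $\eta^3$ and $\eta^{-1}$. Such a point lies on a curve $C_i$ with $k_i=3$ and
$r=2$, which gives $(\frac14,\frac14)$. The two elements of order 6 contribute
$-\frac{\sqrt3}6\sin\frac{2\pi J}3$ to $\phi(J)$, which gives $(\frac14,\frac54)$. The sum is
$(-1,-2)+2(\frac12,\frac32)=(0,1)$.\qed

\begin{say}[Proof of (\ref{sphere.thm})]
If $X$ is a manifold then it is $S^4$ by \cite{hit81, fr-ku}, and $Y$ is round. So $X$ is singular.
By (\ref{twistor.say}.1) and (\ref{3S.RR.lem}),
$$
\chi^0\geq-w_0\qtq{and}d\geq2+u_0-w_0.
$$
There is at least one surface $\Sigma_i$. Indeed, if $\rho$ is trivial at $x_0$ then $\chi^0\geq8$,
and if $\rho$ is nontrivial then some $\Sigma_i$ passes through $x_0$.

Let $G$ be the identity component of the isometry group of $X$. No circle in $G$ acts trivially on
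a surface $\Sigma_i^0$, since it would orient the normal planes. In all three cases $d\geq1$, so a
circle acts nontrivially on every $\Sigma_i^0$ and $\chi^0\geq0$. It follows that $d\geq2$ in all
three cases.

Thus $G$ contains a 2--torus or a subgroup locally isomorphic to $SU(2)$. Such a subgroup has an
open orbit on each $\Sigma_i^0$, so it acts transitively. As $\Sigma_i^0$ is not orientable, $G$
contains no 2--torus, $d=3$ and every $\Sigma_i^0$ is the closed surface $\RR\PP^2$. In particular
there are no crossing points and no $\Sigma_i$ passes through $x_0$. This excludes a special point
with nontrivial $\rho$. A special point with trivial $\rho$ would give $d\geq7$. So there is no
special point, and $d=2+\chi^0$ shows that the singular set of $X$ is a single $\RR\PP^2$, of odd
order $k\geq3$.

Now (\ref{RR.prop}) applies and gives $\nu=0$, $e=2$ and $v=4(k+1)/k^2$. Therefore
$$
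(H^3)=\frac v8=\frac{(k+1)/2}{k^2}.
$$
On the other hand, $Y$ is an integral homology sphere, so by the Gysin sequence $c_1(H)^3$ generates the
equivariant cohomology group $H^6_T(Y,\ZZ)$. The class dual to a free $T$-orbit lies in this group
and has integral 1 over $Z$. Hence $1/(H^3)$ is an integer. This is impossible, since $(k+1)/2>1$ is
relatively prime to $k$.\qed
\end{say}

\end{document}
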